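\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fb}{\mathbb F}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Nc}{\mathcal N}
\newcommand{\hst}{h_{\mathrm{st}}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}

\title[Counts of abelian varieties of bounded height]
{Counts of principally polarized abelian varieties of bounded height over global function fields}
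\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\geq2$, and let $K$ be a global function field with constant field $\Fb_q$ whose characteristic is large in terms of $g$. We prove that the number of principally polarized abelian varieties of dimension $g$ over $K$ of Faltings height at most $M$ is asymptotic to an explicit constant times $M^{g-1}q^{10M}$. Asymptotically all of them are products of $g$ elliptic curves. Those with no elliptic factor, and in particular the geometrically simple ones, number $O(q^{(10-\eta)M})$ for some $\eta=\eta(g)>0$.

The upper bound comes from a dimension estimate for families of abelian varieties over a curve. Theta constants bound the number of bad places in terms of the monodromy on two-torsion. When that number is too large, they destabilize a vector bundle, and this restricts the motion of the bad places.
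\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be a smooth projective geometrically connected curve of genus $\gamma$ over $\Fb_q$, let $p$ be the characteristic, and put $K=\Fb_q(B)$. For every $g\geq2$ and all large $p$, we determine the asymptotic number of principally polarized abelian varieties of dimension $g$ over $K$ of bounded height.

The case $g=1$ is well understood. Over $\Fb_q(t)$ it goes back to de Jong \cite{dJ}, and exact formulas are given in \cite{BPS,Park}. Achenjang \cite{Ach} obtained the asymptotic count over every $K$. In higher dimension, Han and Park \cite{HP} bounded the number of Jacobians of stable hyperelliptic curves over $\Pb^1$ with a marked Weierstrass point, ordered by discriminant. These results all use explicit equations. The full problem asks for the number of rational points of bounded height on the stack $\mathcal A_g$, in the spirit of \cite{ESZB,DY}. For large $g$ the moduli space is of general type, and no such parametrization exists. We have found no asymptotic formula in the literature for any $g\geq2$.

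\medskip

The \emph{Faltings height} $h(A)$ of an abelian variety $A/K$ is the degree of the Hodge bundle of its N\'eron model over $B$. It is a nonnegative integer. All isomorphisms and product decompositions below respect principal polarizations. We say that $A$ has an \emph{elliptic factor} if, over an algebraic closure, $A\simeq E\times A_1$ for an elliptic curve $E$.

Let $\Nc_g(K,M)$ be the number of $K$-isomorphism classes of principally polarized abelian varieties of dimension $g$ with $h(A)\leq M$. Let $\Nc_g^0(K,M)$ count those with no elliptic factor. Put
\[
c_K=\frac{2\,|\Pic^0(B)|\,q^{2-2\gamma}}{(q-1)\,\zeta_K(10)},
\]
where $\zeta_K$ is the zeta function of $B$.

\begin{thm}\label{thm:main}
For every $g\geq2$ there are constants $p_0(g)$ and $\eta(g)>0$ with the following property. If $K$ has characteristic $p\geq p_0(g)$, then for integers $M\geq1$,
\begin{align}
\Nc_g(K,M)&=\frac{c_K^{\,g}}{g!\,(g-1)!\,(1-q^{-10})}\,M^{g-1}q^{10M}+O\bigl(M^{g-2}q^{10M}\bigr),\label{eq:main}\\
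\Nc_g^0(K,M)&=O\bigl(q^{(10-\eta(g))M}\bigr).\label{eq:saving}
\end{align}
All but $O(M^{g-2}q^{10M})$ of the varieties counted in \eqref{eq:main} are products of $g$ elliptic curves over $K$. The implied constants depend on $g$ and $K$.
\end{thm}

The field $K$ is fixed throughout, and no condition is placed on the reduction of $A$. In terms of the multiplicative height bound $Z=q^{12M}$, the order of growth is $Z^{5/6}(\log Z)^{g-1}$.

\medskip

The main point is \eqref{eq:saving}. As in the elliptic counts of \cite{dJ,Park}, we count the points of a space of presentations and divide by a connected group of coordinate changes. Our presentations describe the level-eight cover of $B$ and its map to Siegel space. For large $q$, B\'ezout's theorem reduces the count to a bound for the number of moduli. Once the bad places are fixed, only about $h/p$ moduli remain, up to a factor depending on $g$. The task is therefore to bound the number of directions in which the bad places can move.

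There are at most about $12h$ bad places, by slope inequalities of the kind proved in \cite{Wei,SB,dJS}. This is not enough, since we must get below $10h$. We sort the simple nodes by the orbit of their vanishing cycle modulo two, using the theory of vanishing lattices \cite{Jan,BH}. For large orbits, a single nonzero theta constant gives a sufficient bound. Fixed vanishing cycles are treated by a matching argument and a variant of Zarhin's trick over $\Zb[i]$.

Two kinds of orbit remain, modeled on curves of genus one and two. There the theta constants destabilize a bundle of rank two or four. We then adapt the principle, used in \cite{BHH,LL}, that instability obstructs isomonodromic deformation.

\subsection{Outline of the paper}

Section~\ref{sec:theta} relates heights to the vanishing of theta constants. Section~\ref{sec:cycles} bounds the number of bad places of each type, and Section~\ref{sec:motion} bounds their motion. Section~\ref{sec:param} constructs the parameter spaces and proves \eqref{eq:saving}. Section~\ref{sec:count} completes the proof of Theorem~\ref{thm:main}. Section~\ref{sec:terms} explains the terms of the formula.

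\section{Heights and theta constants}\label{sec:theta}

We assume throughout that $p$ exceeds a bound depending only on $g$, and we enlarge this bound finitely many times. Put $k=\overline{\Fb}_q$ and $\Gamma=\mathrm{GSp}_{2g}(\Zb/8)$. In particular $p\nmid|\Gamma|$. Let $X$ be the fine moduli scheme with level-eight structure, so that $[X/\Gamma]=\mathcal A_g$. Let $X^*$ be its minimal compactification and $\lambda$ the Hodge line bundle. We use \cite{FC} for these spaces and their toroidal compactifications.

\subsection{The level cover}

In this section and the next, $F\supset k$ is algebraically closed and $A$ is a principally polarized abelian variety of dimension $g$ over $F(B)$. Let $\pi\colon C\to B_F$ be the connected Galois cover defined by $A[8]$, with group $G\subset\Gamma$. It is tame, and $A$ is semistable over $C$. Write $\cE$ for the Hodge bundle on $C$.

We divide all degrees and slopes on $C$ by $|G|$. For $P$ above $b$, we normalize $\ord_P$ so that a local parameter $u$ at $b$ has order one. If $\Av_{P|b}$ denotes the average over $\pi^{-1}(b)$, then a line bundle with a nonzero section $\phi$ has degree $\sum_b\Av_{P|b}\ord_P\phi$. The stable height is $\hst=\deg\cE\geq0$.

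Let $S$ be the set of bad places and put $s=|S|$. Call a place \emph{additive} if $A$ is not semistable there. Let $s_a$ be the number of additive places, and put
\[
\hat h=\hst+\tfrac16s_a .
\]

\begin{lem}\label{lem:additive}
A place is additive if and only if a generator $\sigma$ of its inertia group satisfies $(\sigma-1)^2\neq0$ on $A[8]$. Moreover, $\hat h\leq h(A)$.
\end{lem}

\begin{proof}
The first assertion is a case of a criterion of Silverberg and Zarhin \cite{SZ}. The eigenvalues $\alpha$ of $\sigma$ on the $2$-adic Tate module are roots of unity. If $(\sigma-1)^2=0$ modulo $8$, then $(\alpha-1)^2/8$ is integral, which forces $\alpha=1$. So $\sigma$ is unipotent and the place is semistable. Conversely, $(\sigma-1)^2=0$ at a semistable place.

By \cite{Edi}, the Lie algebra of the N\'eron model over $B_F$ is the invariant part of $\pi_*\cE^\vee$. Hence $h(A)-\hst$ is a sum of local terms $\beta_1+\dots+\beta_g$. Here $\beta_i\in[0,1)$ are the exponents of the characters of inertia on the fiber of $\cE$. The eigenvalues of $\sigma$ on the Tate module are the numbers $e^{\pm2\pi i\beta_j}$, and its characteristic polynomial has integer coefficients \cite{HN}.

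At an additive place, all primitive $m$th roots of unity therefore occur for some $m\geq2$. The product of their distances from $1$ is a positive integer. So one of them has exponent in $[\frac16,\frac56]$, and some $\beta_j$ is at least $\frac16$.
\end{proof}

Put $V=A[2]$, with Weil pairing $\langle\,,\rangle$. Let $P$ lie above a semistable bad place. The character lattice $\Xi_P$ of the toric part carries the monodromy pairing, which is integral and positive definite. The toric two-torsion is an isotropic subspace $T_P\subset V$ dual to $\Xi_P/2\Xi_P$. For $c\in\Xi_P/2\Xi_P$, let $m_P(c)$ be the least norm of a vector in the class $c$. The parallelogram law gives
\begin{equation}\label{eq:subadd}
m_P(c)+m_P(c')\geq m_P(c+c').
\end{equation}

If $\Xi_P$ has rank one, its form is $n\ell^2$, and we call $n$ the \emph{multiplicity}. In this case we write $T_P=\{0,v_P\}$ and call $v_P$ the \emph{vanishing cycle}. The place is \emph{simple} if $n=1$. Inertia at a simple place acts on $V$ by the transvection $z\mapsto z+\langle z,v_P\rangle v_P$.

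\subsection{Theta constants}

Let $U$ be the space of functions on $(\Zb/2)^g$. For $v=(a,a')\in V$, let $W_v$ be a multiple of the operator $f(e)\mapsto(-1)^{a'\cdot e}f(e+a)$ with $W_v^2=1$. It is defined up to sign, and $W_vW_w=(-1)^{\langle v,w\rangle}W_wW_v$.

The involutions $W_v\otimes W_v$ commute. They split $U\otimes U$ into lines with eigenvalues $(-1)^{Q(v)}$, one for each quadratic form $Q$ satisfying
\[
Q(v+w)=Q(v)+Q(w)+\langle v,w\rangle .
\]
All quadratic forms below satisfy this identity for the alternating form at hand. A line lies in $\bigwedge^2U$ exactly when $Q$ is \emph{odd}, meaning that it has Arf invariant one. In inequalities, we read the values of $Q$ as the integers $0$ and $1$. Since $Q$ is linear on $T_P$, we may put $m_P(Q)=m_P(Q|_{T_P})$.

The second-order theta constants
\[
x_a(\tau)=\sum_{\ell\equiv a\ (2)}\exp\bigl(2\pi i\,\ell^{\mathsf T}\tau\ell/4\bigr),
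\qquad a\in(\Zb/2)^g,
\]
are modular forms of weight $\frac12$ with no common zero on $X^*$; see \cite{Igu} and \cite[Chapter~V]{FC}. They define a line subbundle $x\subset U\otimes\cO_C$ of degree $-\hst/2$. The $Q$-component of $x\otimes x$ is the square $\theta_Q^2$ of a first-order theta constant, and is a section of $\lambda$. Call $Q$ \emph{nonvanishing} if this section is not identically zero on $C$.

\begin{lem}\label{lem:theta}
The following statements hold.
\begin{enumerate}
\item[(a)] For every $y\in V$ there is a form $Q$ such that both $Q$ and $Q+\langle y,\cdot\rangle$ are nonvanishing.
\item[(b)] Suppose that $A$ has no elliptic factor. For every nondegenerate plane $\Pi\subset V$, some nonvanishing $Q$ equals $1$ on $\Pi\setminus\{0\}$.
\item[(c)] Above a semistable bad place, $\ord_P\theta_Q^2\geq m_P(Q)/4$.
\item[(d)] Above a simple place, the sign of $W_{v_P}$ can be chosen so that $x$ has a local generator $x_++u^{1/4}x_-$. Here $x_\pm\in U^\pm[[u]]$, the spaces $U^\pm$ are the eigenspaces of $W_{v_P}$, and $x_+(0)\neq0$.
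\end{enumerate}
\end{lem}

\begin{proof}
Parts (a) and (b) assert inclusions between constructible subsets of a fixed scheme of finite type over $\Zb$. As $p$ is large, it suffices to prove them over $\mathbb C$. Let $x(z)\in U$ be the vector of second-order theta functions. It is never zero, because $|2\Theta|$ has no base points.

By the addition formula, the components of $x(z)\otimes x(z)$ are the products $\theta_Q(2z)\theta_Q(0)$. Taking $2z=y$ proves (a).

For (b), write $U=U_\Pi\otimes U'$ with $\dim U_\Pi=2$. The forms equal to $1$ on $\Pi\setminus\{0\}$ index the summand $\bigwedge^2U_\Pi\otimes U'\otimes U'$. If all these components of $x(0)\otimes x(0)$ vanish, then $x(0)$ is a pure tensor.

For $y\in\Pi$, let $\theta_y$ be the theta function with characteristic $y$. Its square is a multiple of the pairing of $x(z)$ with $W_yx(0)$. These four squares therefore span a space of dimension two. They are pairwise nonproportional, because the translates of $\Theta$ are distinct. Thus $z\mapsto(\theta_y(2z))_{y\in\Pi}$ is a nonconstant rational map to a smooth intersection of two quadrics in $\Pb^3$.

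That curve has genus one, so the map is a translate of a homomorphism. The divisor of $\theta_0(2z)$ contains one of its fibers. Hence a component of $\Theta$ is invariant under an abelian subvariety of codimension one. By the decomposition theorem \cite[Theorem~4.3.1]{BL}, the components of $\Theta$ are the pullbacks of the theta divisors of the indecomposable factors. So one factor has dimension one.

For (c) and (d), apply the theta transformation law to move the cusp into standard position. Then use Fourier--Jacobi expansions, which are compatible with reduction modulo $p$ \cite[Chapter~V]{FC}. The terms of $\theta_Q$ are $\exp(2\pi i\,\ell^{\mathsf T}\tau\ell/8)$ times roots of unity, and the toric part of $\ell$ lies in the class $Q|_{T_P}$. The valuations of the toric periods are given by the monodromy pairing. This proves (c).

At a simple place, the exponents of the toric parameter in $x_a$ are the numbers $\ell_1^2/4$. They are integers if $a_1=0$, and lie in $\frac14+\Zb_{\geq0}$ if $a_1=1$. Inertia moves only this parameter, and the $x_a$ have no common zero. This proves (d).
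\end{proof}

By part (c), every nonvanishing $Q$ satisfies
\begin{equation}\label{eq:basic}
\hst\geq\frac14\sum_{b\text{ bad and semistable}}\Av_{P|b}m_P(Q).
\end{equation}

\section{Vanishing cycles and the number of bad places}\label{sec:cycles}

\subsection{Blocks}

In an $\Fb_2$-space with an alternating form, join $v$ and $w$ when $\langle v,w\rangle=1$. A \emph{block} is a connected set of vectors that contains $v+w$ whenever it contains joined vectors $v,w$. Its \emph{rank} is the rank of the form on its span. The transvections in the vectors of a block act transitively on it. Put
\[
\varphi_2=\tfrac13,\qquad\varphi_4=\tfrac25,\qquad\varphi_r=\tfrac5{12}\ \ (r\geq6),
\qquad\psi_2=1,\qquad\psi_4=\tfrac35 .
\]

\begin{lem}\label{lem:fraction}
Let $\Delta$ be a block of rank $r\geq2$, and let $Q$ be a quadratic form on its span. Then $Q=1$ on a proportion at least $\varphi_r$ of $\Delta$. If $r\in\{2,4\}$ and $Q$ descends to an odd form on the quotient by the radical, then the proportion is at least $\psi_r$.
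\end{lem}

\begin{proof}
By connectedness, $\Delta$ contains a connected basis of its span. Moves $v\mapsto v+w$ along edges turn any connected basis into one whose graph is a tree \cite[Theorem~3.3]{BH}. The rank of a tree is twice the size of a largest matching.

A tree with a matching of size two contains an induced diagram $A_4$. A tree with a matching of size three contains $A_6$ if its diameter is at least five. Otherwise its diameter is four, and it contains $E_6$.

Each such subdiagram generates a subblock $\Delta_0\subset\Delta$, consisting of its roots modulo two. By transitivity, the proportion on $\Delta$ is the average of the proportions on the translates of $\Delta_0$. So it suffices to treat $\Delta_0$.

For $A_2$ and $A_4$, the set $\Delta_0$ consists of the pairs in a set of three or five points. A quadratic form corresponds to a partition of the points into two parts, and it equals $1$ on the pairs inside a part. For $A_2$ the proportion is $1$ for the odd form and $\frac13$ otherwise. For $A_4$, the ten even forms correspond to partitions of type $(2,3)$ and give $\frac25$. The six odd forms give $\frac35$ or $1$. When $r\in\{2,4\}$, every translate of $\Delta_0$ spans a complement of the radical, so the last assertion follows.

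For $A_6$ and $E_6$, the set $\Delta_0$ has $21$ and $36$ elements. The proportion is at least $\frac25$ by the case $A_4$. It is therefore at least $\frac9{21}$ and $\frac{15}{36}$, respectively.
\end{proof}

The vanishing cycles above simple places form a $G$-stable set, and $G$ contains their transvections. Hence the connected components of this set are blocks. Distinct blocks are orthogonal, so at most $g$ of them have positive rank. A block of rank zero is a single vector, which we call \emph{isolated}.

Let $s_2$, $s_4$ and $s_6$ count the simple places whose blocks have rank $2$, rank $4$ and rank at least $6$. Let $s_0$ count all other semistable bad places. Thus
\[
s=s_a+s_0+s_2+s_4+s_6 .
\]
For a simple place $b$ whose blocks have rank $r\geq2$, the cycles $v_P$ with $P|b$ are uniformly distributed on a union of blocks. So $\Av_{P|b}Q(v_P)\geq\varphi_r$ for every $Q$.

\begin{prop}\label{prop:strict}
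Put $\delta=1/(6g|\Gamma|)$. If $A$ has no elliptic factor, then
\[
\hst\geq\bigl(\tfrac1{12}+\delta\bigr)s_2+\tfrac1{10}s_4+\tfrac5{48}s_6 .
\]
\end{prop}

\begin{proof}
If $s_2=0$, apply \eqref{eq:basic} to any nonvanishing form. Otherwise, some $G$-orbit of rank-two blocks accounts for at least $s_2/g$ places. Choose a triangle $\{v,w,v+w\}$ in one of these blocks. Lemma~\ref{lem:theta}(b) gives a nonvanishing $Q$ that equals $1$ on it.

On every translate of the triangle, $Q$ takes the value $1$ at least once. Averaging over $G$ gives $\Av_{P|b}Q(v_P)\geq\frac13+\frac2{3|G|}$ at the places of this orbit. Now apply \eqref{eq:basic}.
\end{proof}

\subsection{The remaining semistable places}

\begin{prop}\label{prop:all}
For every $A$,
\[
\hst\geq\tfrac{15}{128}s_0+\tfrac1{12}s_2+\tfrac1{10}s_4+\tfrac5{48}s_6 .
\]
In particular, $s\leq12\hat h$.
\end{prop}

\begin{proof}
We apply \eqref{eq:basic} to a suitable principally polarized abelian variety $A'$ isogenous to $A^2$. Averages over $P|b$ are taken on a Galois cover that dominates both level covers.

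\smallskip
\emph{Step 1: a matching.}
Let $Z_1$ be the set of simple places with isolated vanishing cycles. Let $Z_2$ be the set of places of toric rank one and multiplicity two. Join $b\in Z_1$ to $b'\in Z_2$ if $\langle v_P,v_{P'}\rangle=1$ for some $P|b$ and $P'|b'$.

Choose $I\subset Z_1$ to maximize $|I|-|I'|$, where $I'\subset Z_2$ is the set of neighbors of $I$. By maximality, every subset of $Z_1\setminus I$ has at least as many neighbors outside $I'$ as it has elements. Likewise, every subset of $I'$ has at least as many neighbors in $I$ as it has elements. Hall's theorem gives injections along edges
\begin{equation}\label{eq:match}
Z_1\setminus I\longrightarrow Z_2\setminus I',\qquad I'\longrightarrow I .
\end{equation}
Let $R\subset V$ be the span of the vanishing cycles above $I$. It is $G$-stable and orthogonal to all vanishing cycles of simple places. In particular it is isotropic. A place of $Z_2$ belongs to $I'$ exactly when its cycles lie outside $R^\perp$.

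\smallskip
\emph{Step 2: an isogeny.}
Let $\Lambda=T_2A$, $O=\Zb_2[i]$ and $\varpi=1+i$. On $\Lambda\otimes O$ put
\[
\Phi(z\otimes\alpha,z'\otimes\alpha')=\langle z,z'\rangle\,\alpha\overline{\alpha'},
\qquad \Psi=\operatorname{Re}\Phi .
\]
Then $(\Lambda\otimes O,\Psi)$ is the polarized Tate module of $A^2$, and its reduction modulo $\varpi$ is $V$. Define
\[
\Lambda^-=\{z\in\Lambda\otimes O: z\bmod\varpi\in R^\perp\},
\qquad
\Lambda'=\Lambda^-+\varpi^{-1}\{z\in\Lambda: z\bmod2\in R\}.
\]
This is a Galois-stable $O$-lattice. The form $\Psi$ is integral on $\Lambda'$ because $R$ is isotropic. Both $\Lambda'$ and $\Lambda\otimes O$ contain $\Lambda^-$ with index $|R|$, so $\Lambda'$ is self-dual. It therefore defines a principally polarized $A'$, related to $A^2$ by an isogeny of $2$-power degree. Its stable height is $2\hst$.

Consider a place of toric rank one and multiplicity $n$ for $A$. Let $v\in\Lambda$ generate the toric Tate module at $P$. Put $e=1$, $0$ or $-1$ according as $v_P$ lies in $R$, in $R^\perp\setminus R$, or outside $R^\perp$. Then $v'=\varpi^{-e}v$ generates $\Lambda'\cap\mathbb Q_2(i)v$. By the Picard--Lefschetz formula, a generator of inertia acts by
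\begin{equation}\label{eq:PL}
z\longmapsto z+2^en\,\epsilon_0\,\Phi(z,v')\,v',\qquad\epsilon_0\in\Zb_2^\times .
\end{equation}
The character lattice of $A'$ is a Hermitian $\Zb[i]$-lattice of rank one. Its form is therefore $n'(\ell_1^2+\ell_2^2)$, with $n'=2^en$. From now on $m_P$ and $Q$ refer to $A'$, so that
\begin{equation}\label{eq:mprime}
m_P(Q)=n'\bigl(Q(v')+Q(iv')\bigr).
\end{equation}

\smallskip
\emph{Step 3: the contribution of each place.}
Choose $y\in A'[2]$ uniformly at random. Take a pair of forms as in Lemma~\ref{lem:theta}(a), and let $Q$ be either one with probability $\frac12$. Let $\kappa_b$ be the expectation of $\frac18\Av_{P|b}m_P(Q)$. By \eqref{eq:basic} for $A'$, we have $\hst\geq\sum_b\kappa_b$.

The restriction of $\langle y,\cdot\rangle$ to $T_P$ is uniformly distributed. So \eqref{eq:subadd} gives
\begin{equation}\label{eq:mean}
\kappa_b\geq\tfrac1{16}\,\overline m_b,
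\end{equation}
where $\overline m_b$ is the mean of $m_P$ on $\Xi_P/2\Xi_P$. We distinguish four cases.

(i) Suppose that $A$ has toric rank at least two at $b$. The lattice of $A'$ has rank at least four. Write it as $\Zb^a\perp\Xi'$, where $\Xi'$ has rank $a'$ and no vector of norm one. Then $\overline m_b\geq\frac a2+2(1-2^{-a'})\geq\frac{15}8$. Hence $\kappa_b\geq\frac{15}{128}$.

(ii) Suppose that $A$ has toric rank one and $n'\geq2$. Then $\overline m_b=n'$, so $\kappa_b\geq\frac18$.

(iii) Suppose that $b$ is simple, with blocks of rank $r\geq2$. Then $e=0$ and $v'=v$. For such cycles $\Psi(v,w)=\langle v,w\rangle$. By \eqref{eq:PL}, their classes in $\Lambda'/2\Lambda'$ again form blocks, with the same ranks as before. Apply Lemma~\ref{lem:fraction} to the forms $Q(\cdot)$ and $Q(i\,\cdot)$. By \eqref{eq:mprime}, $\kappa_b\geq\varphi_r/4$.

(iv) Every remaining place $b$ has $n'=1$ and lies in $Z_1\setminus I$ or in $I'$. Let $b'$ be its partner under \eqref{eq:match}. Choose $P|b$ and $P'|b'$ whose cycles $v,w$ have odd pairing. For the first injection, both cycles have $e=0$. For the second, they have $e=-1$ and $e=1$. In either case $b'$ has $n'=2$, and $\Phi(w',v')$ is a unit.

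Let $\sigma$ generate inertia at $P$. By \eqref{eq:PL}, $\sigma w'=w'+\epsilon v'$ with $\epsilon\in O^\times$ and $\Psi(w',\epsilon v')$ odd. Therefore, modulo two,
\[
Q(w')+Q(\sigma w')\equiv1+Q(\epsilon v'),\qquad
Q(iw')+Q(i\sigma w')\equiv1+Q(i\epsilon v').
\]
Modulo $2\Lambda'$ we have $\{\epsilon v',i\epsilon v'\}=\{v',iv'\}$. Thus every $Q$ satisfies
\[
m_P(Q)+\tfrac12\bigl(m_{P'}(Q)+m_{\sigma P'}(Q)\bigr)\geq2 .
\]
Averaging over the Galois group gives $\kappa_b+\kappa_{b'}\geq\frac14$.

The pairs in (iv) are disjoint. Use (iv) for both members of each pair, and (i)--(iii) for all other places. This proves the inequality.
\end{proof}

\section{Instability and the motion of the bad places}\label{sec:motion}

In this section $F\supset k$ is only assumed to be separably closed, and all bad places of $A/F(B)$ are assumed to be $F$-rational. Reduction types and slopes are computed over $\overline F$. Harder--Narasimhan filtrations descend to $F$ by \cite[Theorem~1.3.7]{HL}. Put
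\[
\varepsilon=(\hat h+\gamma+1)/p .
\]
Implied constants depend only on $g$.

We use two facts from \cite[Sections~2 and 6]{Lan}. For a bundle on a curve, let $L_{\max}$ and $L_{\min}$ be the limits of $p^{-n}\mu_{\max}$ and $p^{-n}\mu_{\min}$ of its $n$th Frobenius pullback. First, $L_{\max}$ is additive on tensor products. Second, $L_{\max}-\mu_{\max}$ and $\mu_{\min}-L_{\min}$ are at most an absolute constant times the rank times the genus, divided by $p$. By Riemann--Hurwitz and Proposition~\ref{prop:all}, these differences are $O(\varepsilon)$ for bundles of bounded rank on $C$.

\subsection{The bundles attached to small blocks}

Let $\Delta_1,\dots,\Delta_l$ be the blocks of rank $2$ or $4$, and let $r_j$ be the rank of $\Delta_j$. The operators $W_v$ with $v\in\Delta_j$ generate the tensor product of a matrix algebra of size $2^{r_j/2}$ and a commutative semisimple center. The center is spanned by the $W_v$ with $v$ in the radical of the span of $\Delta_j$. These $l$ algebras commute with one another.

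Choose a simultaneous eigenspace of the centers onto which $x$ has nonzero projection, and write it as
\[
U_1\otimes\dots\otimes U_l\otimes U_\infty,\qquad\dim U_j=2^{r_j/2}.
\]
The $W_v$ with $v\in\Delta_j$ act on $U_j$. Those with $v$ in a block of rank at least six act on $U_\infty$.

Give a point $P|b$ the weight $1/|\pi^{-1}(b)|$. For $P$ above a simple place, let $W_P=\pm W_{v_P}$ be the involution of Lemma~\ref{lem:theta}(d), which fixes $x(P)$. Say that $P$ \emph{belongs to} $\Delta_j$ if $v_P\in\Delta_j$. Let $t_j$ be the total weight of these points, so that $\sum_{r_j=r}t_j=s_r$.

Define $\cU_j\subset U_j\otimes\cO_C$ by imposing, at each $P$ belonging to $\Delta_j$, the lattice
\[
(U_j^+\otimes\cO_P)\oplus(U_j^-\otimes u^{1/4}\cO_P),
\]
where $U_j^\pm$ are the eigenspaces of $W_P$. Put
\[
h_j=-2\mu_{\max}(\cU_j),\qquad d_j=\tfrac14\psi_{r_j}t_j-h_j .
\]

\begin{lem}\label{lem:tensor}
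We have $\sum_jh_j\leq\hst-\frac5{48}s_6+O(\varepsilon)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:theta}(d), the projection of $x$ is a nonzero map to $\bigl(\bigotimes_j\cU_j\bigr)\otimes U_\infty$. Decompose $U_\infty\otimes U_\infty$ under the involutions $W_v\otimes W_v$, with $v$ in the span of the blocks of rank at least six. Choose an eigenfunctional that is nonzero on the projection of $x\otimes x$, and let $Q$ be its quadratic form. We obtain a nonzero map
\[
x^{\otimes2}\longrightarrow\bigotimes_j\cU_j^{\otimes2}.
\]
If $v_P$ lies in one of the large blocks and $Q(v_P)=1$, the functional kills $U_\infty^+\otimes U_\infty^+$. So the map vanishes to order at least $\frac14$ at $P$. Lemma~\ref{lem:fraction} now gives
\[
-\hst+\tfrac5{48}s_6\leq2\sum_jL_{\max}(\cU_j)\leq-\sum_jh_j+O(\varepsilon).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:line}
Suppose that $d_j>0$. Then the maximal destabilizing subbundle of $\cU_j$ is a line bundle $\cL_j$, and the following hold.
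\begin{enumerate}
\item[(a)] $\mu_{\max}\bigl(\cL_j^{-1}\otimes(\cU_j/\cL_j)\bigr)\leq-d_j$.
\item[(b)] At a point belonging to $\Delta_j$, the bundle $\cL_j$ has a generator $y_++u^{1/4}y_-$ with $y_\pm\in U_j^\pm[[u]]$. At any other point above a simple place, it has a generator in $U_j[[u]]$.
\item[(c)] Call a point belonging to $\Delta_j$ \emph{transversal} if $y_+(0)\neq0$ and $y_-(0)\neq0$. The transversal points have total weight at least $d_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $r=r_j$. The eigenlines of $\bigwedge^2U_j$ correspond to the odd forms on the span of $\Delta_j$ modulo its radical. The coordinate attached to such a form $Q$ maps $\bigwedge^2\cU_j$ to functions of order at least $\frac14$ at the points with $Q(v_P)=1$. By Lemma~\ref{lem:fraction}, $\bigwedge^2\cU_j$ therefore embeds in a sum of line bundles of degree at most $-\psi_rt_j/4$. Hence
\[
\mu_{\max}\bigl({\textstyle\bigwedge^2}\cU_j\bigr)\leq-\psi_rt_j/4<2\mu_{\max}(\cU_j).
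\]
So the maximal destabilizing subbundle has rank one. Part (a) follows from the inclusion $\cL_j\otimes(\cU_j/\cL_j)\subset\bigwedge^2\cU_j$.

Let $\sigma$ generate inertia at a point $P$ above a simple place, and write $\sigma(u^{1/4})=\zeta u^{1/4}$. Let $\rho$ act as $1$ on $U^+$ and as $\zeta^{-1}$ on $U^-$. By Lemma~\ref{lem:theta}(d), $\rho\otimes\sigma$ preserves the line $x$. So $x(\sigma P')=\rho\,x(P')$ for every $P'$.

The operator $\rho$ is a scalar multiple of $1\pm iW_P$. Hence $\rho W_v\rho^{-1}=\pm W_{\sigma v}$, and it follows that $W_{\sigma P'}=\rho W_{P'}\rho^{-1}$. If $P$ belongs to $\Delta_j$, this shows that $\rho\otimes\sigma$ preserves $\cU_j$. If not, $\rho$ commutes with the $W_{P'}$ for $P'$ belonging to $\Delta_j$, so $1\otimes\sigma$ preserves $\cU_j$.

In either case $\cL_j$ is preserved, since it is canonical. The action on the fiber of $\cU_j$ at $P$ is trivial and the cover is tame. So $\cL_j$ has an invariant local generator, which proves (b).

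The same symmetries preserve the set of nontransversal points. Let $t'$ be its total weight. Since the inertia groups generate a group transitive on $\Delta_j$, the cycles $v_P$ of these points are uniformly distributed on $\Delta_j$.

Choose an eigenfunctional on $U_j\otimes U_j$ that is nonzero on $\cL_j^{\otimes2}$, with quadratic form $Q$. At a point with $Q(v_P)=1$, it pairs $U_j^+$ with $U_j^-$. It therefore vanishes there to order at least $\frac14$, and to order at least $\frac54$ if the point is not transversal. Since $\deg\cL_j^{\otimes2}=-h_j$, we get $h_j\geq\varphi_r(t_j/4+t')$. Together with $t'\leq t_j$, this gives
\[
t'=(1-\varphi_r)t'+\varphi_rt'\leq\bigl(1-\tfrac54\varphi_r\bigr)t_j+h_j\leq\tfrac34t_j+h_j .
\]
Thus $t_j-t'\geq t_j/4-h_j\geq d_j$.
\end{proof}

\subsection{Derivations}

Choose $t\in k(B)$ that is regular and \'etale at every point of $S$, and use $u=t-t(b)$ as the local parameter at $b$. For $\partial\in\Der_k(F)$, put $\xi_b(\partial)=\partial(t(b))$. This defines an $F$-linear map
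\[
\xi\colon\Der_k(F)\longrightarrow F^S,
\]
which records the velocities of the bad places.

Each $\partial$ extends uniquely to a derivation $\tilde\partial$ of $F(C)$ that kills $k(B)$. It preserves $\cO_C$ away from $\pi^{-1}(S)$. Above $b\in S$ the completed local ring is $F[[u^{1/n}]]$ for some $n$ prime to $p$. There $\tilde\partial$ acts by $\partial$ on coefficients, and $\tilde\partial u=-\xi_b(\partial)$. So if $\xi_b(\partial)=0$, then $\tilde\partial$ preserves the local ring and all its ideals.

\begin{prop}\label{prop:motion}
If $A$ has no elliptic factor, then
\[
\operatorname{rank}\xi\leq(10-\delta/2)\,\hat h+O(\varepsilon+1).
\]
\end{prop}

\begin{proof}
Consider a $G$-orbit consisting of $n$ of the blocks $\Delta_j$, and choose $j$ in this orbit with $d_j$ maximal. Suppose that $d_j>0$. Above each place of the orbit, the points belonging to $\Delta_j$ have total weight $1/n$. By Lemma~\ref{lem:line}(c), at least $nd_j$ of these places lie below a transversal point. Select $\lceil nd_j\rceil-1$ of them. Let $Z\subset S$ be the union of the selected sets over all such orbits. Then $|Z|\geq\sum_jd_j-g$.

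We claim that $\xi(\partial)=0$ whenever $\xi(\partial)$ is supported on $Z$. Fix one of the chosen indices $j$. Differentiating coordinates by $\tilde\partial$ gives a rational $\cO_C$-linear map
\[
\beta\colon\cL_j\dashrightarrow\cU_j/\cL_j .
\]
It is regular above every $b\notin Z$. By Lemma~\ref{lem:line}(b), it is also regular at the points above $Z$ that do not belong to $\Delta_j$. At a point above $b\in Z$ that belongs to $\Delta_j$,
\[
\tilde\partial\bigl(y_++u^{1/4}y_-\bigr)\equiv-\frac{\xi_b(\partial)}{4u}\,u^{1/4}y_-\pmod{\cU_j}.
\]
Thus $\beta$ has a pole of order at most one there. The pole is present if the point is transversal and $\xi_b(\partial)\neq0$.

The polar divisor of $\beta$ has degree at most $(\lceil nd_j\rceil-1)/n<d_j$. Lemma~\ref{lem:line}(a) therefore forces $\beta=0$. Hence $\xi_b(\partial)=0$ at every selected place of the orbit, and the claim follows.

Consequently $\operatorname{rank}\xi\leq s-|Z|\leq s-\sum_jd_j+g$. Inserting the definition of $d_j$ and Lemma~\ref{lem:tensor} gives
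\[
\operatorname{rank}\xi\leq\hst+s_a+s_0+\tfrac34s_2+\tfrac{17}{20}s_4+\tfrac{43}{48}s_6+O(\varepsilon+1).
\]
Add $\frac{89}{10}$ times the inequality of Proposition~\ref{prop:all} to $\frac1{10}$ times that of Proposition~\ref{prop:strict}. The result is
\[
9\hst\geq\tfrac{267}{256}s_0+\bigl(\tfrac34+\tfrac\delta{10}\bigr)s_2+\tfrac9{10}s_4+\tfrac{45}{48}s_6 .
\]
Since $10\hat h=10\hst+\frac53s_a$, comparison of coefficients yields
\[
\operatorname{rank}\xi\leq10\hat h-\tfrac\delta{10}s+O(\varepsilon+1).
\]
Finally, $s\geq\operatorname{rank}\xi$ and $10/(1+\delta/10)\leq10-\delta/2$.
\end{proof}

The deformations that fix the bad places are controlled by the next lemma.

\begin{lem}\label{lem:rigid}
We have $\dim_F\Hom(\cE,\cE^\vee)=O(\varepsilon+1)$.
\end{lem}

\begin{proof}
We work over $\overline F$. Let $\mathcal W$ be the maximal destabilizing subbundle of the Lie algebra $\cE^\vee$, and let $a$ be its slope. If $a<0$, there are no nonzero homomorphisms. Suppose that $a\geq0$.

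The $p$th power map is a linear map $\mathrm{Fr}^*\mathcal W\to\cE^\vee$, and $\mu_{\min}(\mathrm{Fr}^*\mathcal W)\geq pa-O(p\varepsilon)$. If this map is nonzero, then $(p-1)a=O(p\varepsilon)$.

If it is zero, then $\mathcal W$ is the Lie algebra of a finite flat subgroup scheme of height one in the semiabelian model. The quotient has stable height $\hst-(p-1)\deg\mathcal W$; see \cite[Section~2]{Yuan} and \cite{GLP}. This height is nonnegative, so $a\leq\hst/(p-1)$.

In both cases $a=O(\varepsilon)$. A homomorphism $\cE\to\cE^\vee$ that vanishes at more than $2a|G|$ points is zero, by comparison of slopes. Hence the dimension is at most $g^2(2a|G|+1)$.
\end{proof}

\section{Parameter spaces}\label{sec:param}

Fix a multiple $\nu$ of $|\Gamma|$ such that $\lambda^\nu$ embeds $X^*$ equivariantly in a projective space $\Pb^N$. Choose the embedding and its equations over a localization of $\Zb$. Then $\nu$, $N$ and the degrees of the equations depend only on $g$. Let $X^\circ\subset X$ be the locus with no elliptic factor. It is open, because its complement in $\mathcal A_g$ is the image of the finite morphism $\mathcal A_1\times\mathcal A_{g-1}\to\mathcal A_g$.

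Fix a vector bundle $\cR$ of rank $|\Gamma|$ and a line bundle $\cM$ on $B$, both over $\Fb_q$. Let $\mathbb A$ be the vector space of tuples consisting of
\begin{itemize}
\item a multiplication $\cR\otimes\cR\to\cR$ and a unit $\cO_B\to\cR$;
\item an endomorphism of $\cR$ for each element of $\Gamma$;
\item sections $f=(f_0,\dots,f_N)$ of $\cR\otimes\cM$.
\end{itemize}
Define a closed subset of $\mathbb A$ by requiring that $\cR$ be a commutative algebra with $\Gamma$-action, and that $f$ be equivariant and satisfy the equations of $X^*$. It is cut out by polynomials of degree at most a constant $D=D(g)$.

Let $Y$ be the open subset on which the following hold. The curve $\widetilde C=\operatorname{Spec}\cR$ is smooth and generically a $\Gamma$-torsor over $B$. The $f_i$ have no common zero, and $f$ sends the generic points of $\widetilde C$ into $X^\circ$.

A point of $Y$ over a field $F$ defines a principally polarized abelian variety over $F(B)$ with no elliptic factor. Its level-eight cover is $\widetilde C$, and its stable height is $\deg\cM/\nu$. The connected group $H=\operatorname{Aut}(\cR)\times\mathbb G_m$ acts on $Y$ by changing the coordinates on $\cR$ and scaling $f$. This does not change the abelian variety. A stabilizer in $H(\Fb_q)$ injects into the automorphism group of a $\Gamma$-torsor, so it has order at most $|\Gamma|$.

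\begin{prop}\label{prop:dimension}
The number $\hat h$ is constant on each irreducible component $Y'$ of $Y_k$, and
\[
\dim Y'-\dim H\leq(10-\delta/3)\,\hat h+O_g(\gamma+1).
\]
\end{prop}

\begin{proof}
The curves $\widetilde C$ form a smooth proper family with a tame action that is generically free on each fiber. Hence the fixed scheme of each nontrivial subgroup of $\Gamma$ is finite \'etale over $Y'$. The number of branch points with a given inertia type is therefore constant. By Lemma~\ref{lem:additive}, $s_a$ is constant, and so is $\hat h$.

Let $y$ be the generic point of $Y'$, and let $A$ be the corresponding abelian variety. Adjoin the coordinates of its bad places to $k(Y')$, and let $F$ be the separable closure of the resulting field. Then $\dim_F\Der_k(F)=\dim Y'$. Proposition~\ref{prop:motion} bounds the rank of $\xi$, so it remains to bound its kernel.

Let $\partial\in\ker\xi$. Then $\tilde\partial$ preserves $\cO_{\widetilde C}$ and all ideals supported above $S$. The map from a component $C$ of $\widetilde C$ extends to a smooth toroidal compactification of $X$, and meets the boundary only above $S$. So contraction with $\tilde\partial$ takes logarithmic one-forms to regular functions on $C$. The logarithmic cotangent bundle is $\operatorname{Sym}^2\cE$ \cite[Chapter~IV]{FC}. We obtain a linear map
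\[
\mathrm{KS}\colon\ker\xi\longrightarrow\Hom(\cE,\cE^\vee),
\]
whose rank is $O(\varepsilon+1)$ by Lemma~\ref{lem:rigid}.

Suppose that also $\mathrm{KS}(\partial)=0$. Then $\tilde\partial$ kills the ratios $f_i/f_j$ on $C$, and by equivariance on all of $\widetilde C$. Hence $\tilde\partial f=cf$ for a rational function $c$. This function is regular because the $f_i$ have no common zero. It is also $\Gamma$-invariant, so $c\in F$.

The difference $\phi=\tilde\partial-1\otimes\partial$ is a linear endomorphism of $\cR\otimes F$. The derivation $\tilde\partial$ respects the multiplication, the unit and the action of $\Gamma$. These identities, together with $\tilde\partial f=cf$, say that $\partial y$ is the image of $(-\phi,c)\in\operatorname{Lie}(H)\otimes F$ under the infinitesimal action at $y$.

Finally, $\partial$ is determined by $\partial y$ and $\xi(\partial)$, since $t$ is \'etale at the bad places. So $\dim\ker\mathrm{KS}\leq\dim H$. Altogether,
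\[
\dim Y'-\dim H\leq(10-\delta/2)\,\hat h+O(\varepsilon+1).
\]
For $p$ large in terms of $g$, the term $O(\hat h/p)$ is at most $\delta\hat h/6$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:saving}]
Let $A/K$ have no elliptic factor and height at most $M$. Let $\pi\colon\widetilde C\to B$ be the normalization of $B$ in the $\Gamma$-torsor of level structures, and put $\cR=\pi_*\cO_{\widetilde C}$. The inertia groups act trivially on the fibers of $\lambda^\nu$. So $\lambda^\nu$ descends to a line bundle $\cM$ on $B$, of degree $\nu\hst\in[0,\nu M]$. Thus $A$ comes from a point of $Y(\Fb_q)$ for this pair $(\cR,\cM)$.

By Lemma~\ref{lem:additive} and Proposition~\ref{prop:all}, we have $\hat h\leq M$ and $s\leq12M$. Tameness gives $\deg\cR\geq-6|\Gamma|M$. Also $\mu_{\max}(\cR)\leq0$, by adjunction and because separable pullback preserves semistability. Hence all slopes of $\cR$ lie in $[-6|\Gamma|M,0]$.

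There are $O_K(M^{|\Gamma|+1})$ possible pairs $(\cR,\cM)$. Indeed, $\cR$ has $O(M^{|\Gamma|})$ possible Harder--Narasimhan polygons. The number of semistable bundles of given rank and degree is bounded in terms of $K$ and the rank. By Serre duality, so are the extension groups between the successive pieces. For each pair, Riemann--Roch gives $\dim\mathbb A\leq c_1M+O_K(1)$, with $c_1$ depending only on $g$.

The degrees of the irreducible components of a set cut out in $\mathbb A$ by equations of degree at most $D$ sum to at most $D^{\dim\mathbb A}$ \cite[Proposition~2.3]{HS}. An irreducible affine variety of degree $d$ and dimension $m$ has at most $dq^m$ points with coordinates in $\Fb_q$; see \cite[Lemma~2.1]{BVY}.

Apply these bounds to the components of $Y_k$ with $\hat h\leq M$. Distinct isomorphism classes give disjoint $H(\Fb_q)$-orbits. Each orbit has size at least $|H(\Fb_q)|/|\Gamma|\gg_gq^{\dim H}$, since $H$ is connected of rank at most $|\Gamma|+1$. Proposition~\ref{prop:dimension} gives
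\[
\Nc^0_g(K,M)\ll_KM^{|\Gamma|+1}\,D^{c_1M}\,q^{(10-\delta/3)M}.
\]
If $p>D^{13c_1/\delta}$, this proves \eqref{eq:saving} with $\eta=\delta/4$.
\end{proof}

\section{Proof of the counting formula}\label{sec:count}

We first recall the count of elliptic curves, with the error term that we need. The argument is the divisor convolution of \cite{dJ,BPS,Park}, carried out over $B$ as in \cite{Ach}.

\begin{lem}\label{lem:elliptic}
The number of elliptic curves over $K$ of height exactly $m$ is
\[
e(m)=c_Kq^{10m}+O_K(q^{6m}).
\]
\end{lem}

\begin{proof}
Consider Weierstrass data $(\cL,a_4,a_6)$ with $\deg\cL=d$, $a_i\in H^0(B,\cL^i)$ and nonzero discriminant. The discriminant vanishes exactly when $(a_4,a_6)=(-3c^2,2c^3)$ with $c\in H^0(B,\cL^2)$. By Riemann--Roch, the count of these data, weighted by automorphisms, is
\[
w_d=\frac{|\Pic^0(B)|\,q^{10d+2-2\gamma}}{q-1}+O_K(q^{2d}).
\]
Each datum is uniquely a minimal datum twisted by an effective divisor. If $w'_m$ is the weighted count of minimal data, then
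\[
\sum_dw_dT^d=Z_B(T)\sum_mw'_mT^m,
\]
where $Z_B(q^{-z})=\zeta_K(z)$. The function $1/Z_B(T)$ is holomorphic for $|T|<q^{-1/2}$. Hence $w'_m=\frac12c_Kq^{10m}+O_K(q^{2m})$. Every curve has weight $\frac12$, except for some of the $O_K(q^{6m})$ curves with $a_4a_6=0$.
\end{proof}

\begin{lem}\label{lem:weil}
For $2\leq n\leq g$, the number of Weil restrictions $\Res_{L/K}E$ of height $m$, where $L/K$ is separable of degree $n$ and $E/L$ is an elliptic curve, is $O_K(q^{10m})$.
\end{lem}

\begin{proof}
All degrees are taken over $\Fb_q$. Let $d$ be the degree of the discriminant of $L/K$. N\'eron models commute with Weil restriction, and the direct image of the structure sheaf has degree $-d/2$. So the Hodge bundle of $E$ has degree $m-d/2\geq0$.

There are $O_K(q^d)$ possible discriminant divisors. The extension is tame, and the tame fundamental group of the complement of such a divisor has at most $2\gamma+d+1$ topological generators. Hence there are $O_K((n!\,q)^d)$ fields $L$.

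By the Weil bound and Riemann--Hurwitz, each $L$ has $O_K((4q)^{d/2})$ line bundles of a given degree. Each line bundle of degree $m-d/2$ carries at most $q^{10(m-d/2)+2n}$ pairs $(a_4,a_6)$. The total is
\[
\ll_Kq^{10m}\sum_{d\geq0}\bigl(2\,n!\,q^{-7/2}\bigr)^d,
\]
and the series converges for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have proved \eqref{eq:saving}. Take $p$ large enough that it holds in all dimensions from $2$ to $g$.

Over a separable closure, a principally polarized abelian variety is uniquely a product of indecomposable ones \cite{Deb}, and the Galois group permutes the factors. Each orbit of elliptic factors descends to a Weil restriction $\Res_{L/K}E$. The remaining factors together descend to a variety with no elliptic factor. Heights are nonnegative and add in products.

Suppose that $A$ is not a product of $g$ elliptic curves over $K$. Then it is a product of at most $g-1$ of these pieces. By \eqref{eq:saving} and Lemmas~\ref{lem:elliptic} and \ref{lem:weil}, there are $O(q^{10m})$ pieces of height $m$. Hence the number of such $A$ with $h(A)\leq M$ is $O(M^{g-2}q^{10M})$.

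Products of $g$ elliptic curves correspond bijectively to multisets of $g$ isomorphism classes. Those with a repeated factor number $O(M^{g-2}q^{10M})$. Up to this error, the number of products is therefore
\[
\frac1{g!}\sum_{m_1+\dots+m_g\leq M}e(m_1)\cdots e(m_g)
=\frac{c_K^{\,g}}{g!}\sum_{m=0}^M\binom{m+g-1}{g-1}q^{10m}+O\bigl(M^{g-2}q^{10M}\bigr).
\]
The last sum equals
\[
\frac{M^{g-1}q^{10M}}{(g-1)!\,(1-q^{-10})}+O\bigl(M^{g-2}q^{10M}\bigr).
\]
This proves \eqref{eq:main} and the statement about products.
\end{proof}

\section{The terms of the formula}\label{sec:terms}

The factor $M^{g-1}$ counts the ways of dividing the height among $g$ elliptic curves. Weil restrictions of elliptic curves also satisfy a bound with exponent $10$, but they use up dimension with fewer factors. They are absorbed in the error term of \eqref{eq:main}.

The exponent $10$ can be read off from Section~\ref{sec:motion}. A general elliptic surface of height $h$ has $s_2=12h$ simple places and a single block of rank two. Its bundle $\cU_1$ has degree $-3h$, and its destabilizing line $x$ has degree $-h/2$. Thus $d_1=2h$, which leaves $12h-2h=10h$ moduli. For every other type of bad place, the comparison in Proposition~\ref{prop:motion} is strict. For blocks of rank two it becomes strict by Lemma~\ref{lem:theta}(b), which is where the absence of elliptic factors is used.

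We have not made $p_0(g)$ explicit. Large characteristic is used for tameness, for the facts transferred from $\mathbb C$, for the terms of size $\hat h/p$, and for the B\'ezout factor. The argument does not cover small characteristics, and it does not determine the true exponent of $\Nc_g^0(K,M)$.

\end{document}
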